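\documentclass[oneside]{amsart}
\usepackage[letterpaper, total={6.5in, 8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\df}{\mathfrak{X}_{\mu}}
\newcommand{\kf}{\mathfrak{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
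\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Generic well-posedness and controllability of the Euler equations]{Generic global well-posedness and controllability by small forces \\ for the Euler equations in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On any compact Riemannian three-manifold, with or without boundary, we prove that the forces for which a given smooth initial velocity yields a smooth global solution of the incompressible Euler equations are dense in $L^1_tL^2_x$. It follows that for Baire generic data and forces in the energy class there is a unique global admissible weak solution. It satisfies the energy equality and is the strong limit of the Navier-Stokes solutions. We also prove that two smooth velocity fields with the same energy and the same component along the Killing fields can be joined in time $T$ by a force of total size $O(T^{-1/2})$. Thus Killing fields are the only steady or periodic flows that are stable under small forces, and every nontrivial three-dimensional wave of Heslin and Preston is unstable in this sense. The construction stores energy in short Kelvin waves and shows that these can be turned, reshaped and relocated at no cost.
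\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An ideal fluid subject to a body force $f$ moves according to the Euler equations
\begin{equation}\label{euler}
\begin{split}
&\partial_t u+\nabla_uu=-\nabla p+f,\\
&\diver u=0 .
\end{split}
\end{equation}
Smooth solutions exist for a short time, and in two dimensions for all time; see Majda and Bertozzi \cite{MB}. In three dimensions classical solutions can break down; see \cite{Elgindi} and the recent work \cite{ABC}. The energy estimate survives, and it singles out initial velocities in $L^2$ and forces in $L^1_tL^2_x$ as natural data. In this class uniqueness fails, even for weak solutions obeying the energy inequality \cite{DS}, and it fails for a dense set of initial velocities \cite{SW}.

One can still ask what happens for typical data. In two dimensions the equations are well-posed on a residual subset of $L^2$, by work of Lions \cite{Lions} and Galeati \cite{Galeati}. The argument combines weak-strong uniqueness with the density of the data that have global smooth solutions. For the three-dimensional Navier-Stokes equations, density results for the force go back to Fursikov \cite{Fursikov}. For the three-dimensional Euler equations the density in the energy class has, to our knowledge, been missing. The known global smooth solutions are very special.

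One family of such solutions was recently constructed by Heslin and Preston \cite{HP}, within Arnold's geometric description of fluid motion \cite{AK}. Their solutions are time-periodic waves of arbitrary amplitude carried by a Killing field. They include the Kelvin waves of a rotating cylinder and analogues of Rossby-Haurwitz waves on the three-sphere, and it is asked in \cite{HP} whether they are stable. In the energy norm this is a case of a problem raised by Shnirelman \cite{Sh1,Sh2}: can a flow be changed into any other flow of the same energy and momentum by a force whose time integral is arbitrarily small? His results concern planar and parallel flows. The controllability theorems available for general three-dimensional flows \cite{Glass,Nersisyan} use controls that are not small.

This paper solves the density problem and Shnirelman's problem on every compact three-manifold. Any smooth initial velocity has a global smooth solution after an arbitrarily small change of the force in $L^1_tL^2_x$ (Theorem \ref{density}). Hence \eqref{euler} is globally well-posed for generic data in the energy class (Theorem \ref{generic}). Moreover, the energy and the momenta associated with Killing fields are the only obstructions to control by small forces (Theorem \ref{control}).

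The proof has a large-scale and a small-scale part. At large scales we allow the fluid to feel a nonnegative Reynolds stress, whose total trace is at most the energy missing from the mean flow. Such relaxed solutions are familiar from \cite{DM,DS}, and are easy to construct for all time. Convex integration turns them into rough weak solutions. We need smooth fields instead, since only these give a stability estimate, and the error must be small in $L^2$ and not merely in a negative Sobolev norm. The oscillations that produce the stress must therefore follow the true dynamics to leading order.

At small scales we keep the missing energy in a single short Kelvin wave. Left alone, such a wave exerts a stress over which we have no control. The main point is that it can be exchanged, almost instantly and with almost no force, for any other wave of the same total energy. The basic mechanism is the following. A weak shear turns the velocity of a layered flow one way if it bends the layers, and the opposite way if it slides along them. The orientation of the layers can be changed for free. By matching this orientation to the sign of the shear, we make a weak periodic shear turn the velocity in the same sense everywhere.

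The force is essential to the method, and it is small only in $L^1_tL^2_x$. We make no claim about the equations with $f$ fixed equal to zero.

Section \ref{ideal} states the results and reduces them to an approximation theorem for relaxed solutions. Section \ref{kelvin} introduces the waves, and Section \ref{shear} shows that all shear flows of equal energy are connected at no cost. Section \ref{threeD} proves the approximation theorem. Section \ref{future} lists some open questions, and Appendix \ref{aux} contains three deferred proofs.

\section{Ideal Hydrodynamics}\label{ideal}

Throughout, $(M,g)$ is a compact, connected, oriented Riemannian three-manifold, possibly with boundary. We write $\df$ for the smooth divergence-free fields tangent to $\partial M$, and $H$ for the closure of $\df$ in $L^2$. The $L^2$ norm and inner product are $\|\cdot\|$ and $\ip{\cdot,\cdot}$, the orthogonal projection onto $H$ is $\PP$, and $V=H\cap H^1$. Gradients can be absorbed in the pressure, so forces take values in $H$. A smooth curve $u(t)$ in $\df$ solves \eqref{euler} with the force
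\[
\E(u)=\partial_tu+\PP\nabla_uu .
\]
Let $\Def u$ be the symmetric part of $\nabla u$. Let $\kf\subset\df$ be the space of Killing fields tangent to the boundary, which may be zero, and let $\Pi$ be the orthogonal projection onto $\kf$. Since $\ip{\nabla_uu,u}=0$ and $\ip{\nabla_uu,X}=0$ for $X\in\kf$, neither $\|u\|$ nor $\Pi u$ can change by more than $\int\|\E(u)\|\,dt$.

\begin{theorem}\label{density}
Let $u_0\in\df$, $f\in L^1(0,\infty;H)$ and $\eps>0$. There is a smooth curve $U\colon[0,\infty)\to\df$ with
\[
U(0)=u_0,\qquad \int_0^\infty\|\E(U)-f\|\,dt<\eps .
\]
\end{theorem}

An \emph{admissible solution} with data $(u_0,f)$ is a weakly continuous curve $v\colon[0,\infty)\to H$ with $v(0)=u_0$ that satisfies \eqref{euler} when tested against smooth curves in $\df$, and obeys
\begin{equation}\label{energy}
\|v(t)\|^2\le\|u_0\|^2+2\int_0^t\ip{f,v}\,ds\qquad\text{for all }t\geq0 .
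\end{equation}
By a \emph{Leray solution} we mean a Leray-Hopf solution of the Navier-Stokes equations with viscous term $2\nu\ip{\Def v,\Def\varphi}$, $\varphi\in V$. If there is a boundary, this is the free-slip condition. Leray solutions exist for all data in $H\times L^1(0,\infty;H)$.

\begin{theorem}\label{generic}
There is a dense $G_\delta$ subset $\mathcal G$ of $H\times L^1(0,\infty;H)$ such that the following hold for all $(u_0,f)\in\mathcal G$.
\begin{enumerate}
\item[(i)] There is exactly one admissible solution $u$. It belongs to $C([0,\infty);H)$ and satisfies \eqref{energy} with equality.
\item[(ii)] Admissible solutions whose data tend to $(u_0,f)$ converge to $u$ in $H$, locally uniformly in time.
\item[(iii)] As $\nu\to0$, any Leray solutions $v^\nu$ with data $(u_0,f)$ converge to $u$ in the same sense, and $\nu\int_0^T\|\Def v^\nu\|^2dt\to0$ for every $T$.
\end{enumerate}
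Moreover, for each $u_0\in\df$ the set of $f$ with $(u_0,f)\in\mathcal G$ is a dense $G_\delta$.
\end{theorem}

\begin{theorem}\label{control}
There is a constant $C$, depending only on $(M,g)$, with the following property. If $u_0,u_1\in\df$ satisfy $\|u_0\|=\|u_1\|$ and $\Pi u_0=\Pi u_1$, then for every $T>0$ there is a smooth curve $U\colon[0,T]\to\df$ with
\[
U(0)=u_0,\qquad U(T)=u_1,\qquad\int_0^T\|\E(U)\|\,dt\le C\Big(\frac{\|u_0\|}{T}\Big)^{1/2}.
\]
\end{theorem}

Call a set $S\subset\df$ \emph{stable under small forces} if for every $\delta>0$ there is $\eps>0$ such that each smooth curve which starts in $S$ and has $\int\|\E(U)\|\,dt<\eps$ stays within $L^2$ distance $\delta$ of $S$.

\begin{corollary}\label{stability}
A subset of $\df$ that is compact in $H$ is stable under small forces if and only if it consists of Killing fields.
\end{corollary}

\begin{proof}
If $X\in\kf$, then $\frac{d}{dt}\frac12\|U-X\|^2=\ip{\E(U),U-X}$, which gives stability. Suppose instead that $S$ contains $X+w$, with $X\in\kf$ and $0\neq w\perp\kf$. Take an orthonormal sequence $w_k\in\df$ orthogonal to $\kf$. By Theorem \ref{control} each field $X+\|w\|w_k$ is reached from $X+w$ with an arbitrarily small force. By compactness, only finitely many of them lie within $\|w\|/2$ of $S$.
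\end{proof}

\begin{example}[Generalized Rossby-Haurwitz Waves]
On the round three-sphere, $\kf$ is the sum of the curl eigenspaces with eigenvalues $\pm2$. The waves of \cite{HP} have the form $X+q(t)$, where $X$ is a Hopf field and $q(t)$ rotates in a curl eigenspace. If the eigenvalue is not $\pm2$ and $q\ne0$, the wave is unstable under small forces, even modulo isometries. Indeed, it can be converted into any other such wave with the same $X$ and the same $\|q\|$. Choosing the new eigenvalue large and of either sign, we can give the helicity $\ip{u,\curl u}$ either sign.
\end{example}

\begin{example}[Kelvin Waves in a Cylinder]
On the flat solid torus $D^2\times S^1$, the space $\kf$ is spanned by $\partial_\theta$ and $\partial_z$. A Kelvin wave is the sum of $\partial_\theta$ and a mode with angular and axial wavenumbers $(n,m)\neq(0,0)$. The mode is orthogonal to $\kf$. Hence all Kelvin waves of the same energy can be converted into one another by arbitrarily small forces.
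\end{example}

All three theorems follow from an approximation theorem for the following objects.

\begin{definition}
Let $u$ and $f$ be smooth curves in $\df$ on $[0,T]$, let $m_0>0$, and put
\begin{equation}\label{reserve}
m(t)=m_0+\|u(0)\|^2-\|u(t)\|^2+2\int_0^t\ip{f,u}\,ds .
\end{equation}
We call $(u,f,m_0)$ a \emph{relaxed solution} if for each $t$ there is a continuous symmetric tensor field $R\geq0$ such that
\begin{equation}\label{relaxed}
\int_M\tr R<m(t),\qquad\ip{\E(u)-f,\varphi}=\int_MR:\nabla\varphi\quad\text{for all }\varphi\in V .
\end{equation}
\end{definition}

Thus $m(t)$ is the energy available to the small scales if they receive the amount $m_0$ at the start.

\begin{theorem}\label{realization}
Let $(u,f,m_0)$ be a relaxed solution on $[0,T]$ and let $\eps>0$. There is a smooth curve $U\colon[0,T]\to\df$ with $U(0)=u(0)$ and
\[
\int_0^T\|\E(U)-f\|\,dt<\sqrt{m_0}+\eps,\qquad\|U(T)-u(T)\|<\sqrt{m(T)}+\eps .
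\]
\end{theorem}

This is proved in Sections \ref{kelvin}--\ref{threeD}. There are many relaxed solutions, by the next statement, whose proof is in Appendix \ref{aux}.

\begin{proposition}\label{abundance}
Let $u_0\in\df$, let $f\colon[0,T]\to\df$ be smooth, and let $\eta>0$. There is a relaxed solution $(u,f',m_0)$ on $[0,T]$ with
\[
\|u(0)-u_0\|+\int_0^T\|f'-f\|\,dt+m_0<\eta .
\]
If $f=0$, we may take $f'=0$ and $\Pi u(t)=\Pi u_0$.
\end{proposition}

It is convenient to allow discontinuities in time. A \emph{chain} is a piecewise smooth curve in $\df$ with finitely many jumps, possibly at the endpoints. Its \emph{cost} relative to $f$ is $\int\|\E(U)-f\|\,dt$ plus the sum of the $L^2$ norms of the jumps. If $f$ is not mentioned, it is zero. A chain can be replaced by a smooth curve with the same endpoints and duration, at an arbitrarily small increase in cost. To do so, extend the two pieces smoothly past each break and interpolate between them over a very short time.

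We also use the self-adjoint operator $A$ on $H$ defined by the form $\|\Def\varphi\|^2$ on $V$. By Korn's inequality \cite{CJ} it has compact resolvent and kernel $\kf$. By elliptic regularity its eigenfields are smooth, and $A^{-1}$ maps smooth fields orthogonal to $\kf$ to smooth fields; see \cite{SS} for the boundary condition.

\begin{proof}[Proof of Theorem \ref{density}]
On $[0,1]$, approximate $f$ by a smooth force and apply Proposition \ref{abundance} and Theorem \ref{realization}. With a small initial jump, this gives a chain from $u_0$ of cost less than $\eps/4$. Continue from its endpoint in the same way, with cost less than $2^{-k-2}\eps$ on $[k,k+1]$, and smooth the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Let $U$ be a smooth curve on $[0,k]$, and let $v$ be an admissible solution ($\nu=0$) or a Leray solution with data $(u_0,f)$. The usual weak-strong argument \cite{Lions} gives
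\[
\|(v-U)(t)\|^2\le\|u_0-U(0)\|^2+\int_0^t\Big(2\|\nabla U\|_\infty\|v-U\|^2+2\|f-\E(U)\|\,\|v-U\|+\nu\|\Def U\|^2\Big)ds .
\]
By Gronwall's lemma there is $C_U\geq1$ such that
\begin{equation}\label{weakstrong}
\sup_{[0,k]}\|v-U\|\le C_U\big(D_U(u_0,f)+\sqrt\nu\big),\qquad D_U(u_0,f)=\|u_0-U(0)\|+\int_0^k\|f-\E(U)\|\,dt .
\end{equation}
Let $\mathcal O_k$ be the set of data for which $C_UD_U<1/k$ for some $U$. It is open. By Theorem \ref{density} it is dense, and so is its slice over any $u_0\in\df$. Put $\mathcal G=\bigcap_k\mathcal O_k$.

Given data in $\mathcal G$, let $U_k$ be corresponding curves. By \eqref{weakstrong}, Leray solutions satisfy $\limsup_{\nu\to0}\sup_{[0,k]}\|v^\nu-U_k\|\le1/k$. Hence $U_k$ and $v^\nu$ converge in $H$, locally uniformly in time, to a common limit $u$. Since $U_k(0)\to u_0$ and $\E(U_k)\to f$, the limit is a continuous weak solution with energy equality. By \eqref{weakstrong}, any admissible solution whose data are close enough to $(u_0,f)$ is within $1/k$ of $U_k$ on $[0,k]$. This gives uniqueness and (ii). Comparing the energy inequality for $v^\nu$ with the energy equality for $u$ shows that the dissipation tends to zero.
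\end{proof}

\begin{proof}[Proof of Theorem \ref{control}]
We may assume $u_0\ne0$. Apply Proposition \ref{abundance} with $f=0$ to $u_0$, and call the resulting curve $v_0$. Apply it also to $-u_1$, and reverse the result by $v(t)\mapsto-v(T-t)$ to get $v_1$. Then $v_0(0)$ and $v_1(T)$ are within $\eta$ of $u_0$ and $u_1$, we have $\Pi v_0=\Pi v_1$, and the corresponding stresses obey
\[
\|v_j\|^2+\int_M\tr R_j\le\|u_0\|^2+O(\eta).
\]
Put $s=t/T$ and $u=(1-s)v_0+sv_1$. The tensor $S=T^{-1}\Def A^{-1}(v_1-v_0)$ represents the term $T^{-1}(v_1-v_0)$ in $\partial_tu$, and $\|S\|\le C\|u_0\|/T$. The identity in \eqref{relaxed} holds with $f=0$ and
\[
R=(1-s)R_0+sR_1+s(1-s)(v_1-v_0)\otimes(v_1-v_0)+S+|S|g\ \geq0 ,
\]
because multiples of $g$ do not contribute to it. Moreover $\|u\|^2+\int\tr R\le\|u_0\|^2+C\|u_0\|/T+O(\eta)$. For small $\eta$, therefore, $(u,0,m_0)$ is a relaxed solution with $m_0=2C\|u_0\|/T$ and $m(T)=m_0+O(\eta)$. Apply Theorem \ref{realization} and add a jump at each end.
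\end{proof}

\section{Kelvin Waves}\label{kelvin}

Let $S^1=\R/2\pi\Z$. A bar denotes the mean over $\theta\in S^1$, and $L^2(S^1)$ norms use normalized measure. A \emph{profile} is a function on $S^1$ with mean zero.

A \emph{wave} on $M$ is a triple $(\phi,a,\Psi)$. Here $\Psi(x,\theta)$ is smooth, is a scalar profile for each $x$, and vanishes for $x$ outside a compact subset of the interior. Near that subset, $\phi$ is a smooth function and $a$ a smooth vector field, with
\[
d\phi\neq0,\qquad a\ne0,\qquad d\phi(a)=0 .
\]
The \emph{energy density} is $e=\overline{\Psi^2}\,|a|^2$, and the \emph{total energy} is $\int_Me$. Let $\Psi^{(-1)}$ be the primitive of $\Psi$ in $\theta$ with mean zero. The velocity of the wave at wavelength $\ell$ is
\begin{equation}\label{wave}
w^\ell=\ell\curl\Big(\Psi^{(-1)}\big(x,\tfrac{\phi}{\ell}\big)\frac{a\times\nabla\phi}{|\nabla\phi|^2}\Big)=\Psi\big(x,\tfrac\phi\ell\big)\,a+\ell\,Z\big(x,\tfrac\phi\ell\big),
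\end{equation}
where $Z$ is smooth. Thus $w^\ell\in\df$, and $\|w^\ell\|^2\to\int e$ as $\ell\to0$. On $\T^3=(S^1)^3$ we also allow $\phi$ to have a linear part with rational coefficients, and then use only those $\ell$ for which $\phi/\ell$ is defined modulo $2\pi$.

\subsection{Evolution for a short time}
The leading-order dynamics is that of the exact waves of Kelvin and of Craik and Criminale \cite{CC}, which also underlies the stability theory of \cite{FV,LH}. For oscillations of amplitude one, expansions to higher order are delicate \cite{Cheverry}. We need only the first order in time.

\begin{lemma}\label{drift}
Let $u(t)$, $0\le t\le1$, be a smooth curve in $\df$, and put $D_t=\partial_t+\nabla_u$. Every wave at $t=0$ extends to a smooth family of waves such that, with $n=\nabla\phi/|\nabla\phi|$,
\begin{equation}\label{kelvinode}
D_t\phi=0,\qquad D_ta=-\nabla_au+2g(n,\nabla_au)\,n ,
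\end{equation}
and
\begin{equation}\label{residual}
\Big\|\E(u+w^\ell)-\E(u)-\PP\big(\diver(\overline{\Psi^2}a)\,a\big)\big|_{t=0}\Big\|\le\big(\|\Psi\|_\infty^2\|\nabla_aa\|\big)\big|_{t=0}+C(t+\ell).
\end{equation}
If $|a|=1$ initially, then at $t=0$
\begin{equation}\label{localenergy}
\partial_te=-\nabla_ue-2e\,g(a,\nabla_au)-\diver(\overline{\Psi^3}a).
\end{equation}
If initially $\Psi$ is independent of $x$ and $\diver a=0$, then $\Psi$ does not change. All bounds are uniform when $u,d\phi,a,\Psi$ are bounded in $C^\infty$ and $|d\phi|,|a|$ are bounded below.
\end{lemma}

\begin{proof}
Define $\phi$ and $a$ by \eqref{kelvinode}. The condition $d\phi(a)=0$ persists, since $D_t(d\phi(a))=d\phi(D_ta-\nabla_au)=0$. Put $b=d\phi(Z)$. From $\diver w^\ell=0$ we get $\partial_\theta b=-\diver_x(\Psi a)$, and $b$ has mean zero. Let
\[
Q=\Psi\nabla_a\Psi+b\,\partial_\theta\Psi ,
\]
where $\nabla_a$ acts at fixed $\theta$. Integration by parts in $\theta$ gives
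\[
\overline Q=\diver(\overline{\Psi^2}a),\qquad 2\,\overline{\Psi Q}=\diver(\overline{\Psi^3}a).
\]
If $\gamma_t$ is the flow of $u$, define $\Psi(t,\gamma_t(x),\theta)=\big(\Psi-t(Q-\overline Q)\big)(0,x,\theta)$. This gives \eqref{localenergy}, and also the claim about constant $\Psi$, since then $Q=0$.

Now expand $\partial_tU+\nabla_UU$ for $U=u+w^\ell$. The terms of order $1/\ell$ carry the factor $D_t\phi+\Psi\,d\phi(a)=0$. What remains is
\[
\partial_tu+\nabla_uu+(D_t\Psi+Q)\,a+\Psi^2\nabla_aa+2\Psi\,g(n,\nabla_au)\,n+O(\ell),
\]
evaluated at $\theta=\phi/\ell$. The term along $n$ equals $\ell\nabla\big(2\Psi^{(-1)}g(n,\nabla_au)/|\nabla\phi|\big)+O(\ell)$. Finally, $D_t\Psi+Q=\overline Q|_{t=0}+O(t)$.
\end{proof}

\subsection{Replacing one wave by another}
On its own length scale a wave looks like a shear flow on $\R^3$. For a function $F$ on $\R^3$, put
\[
\|F\|_K=\sup_{\mathcal Q}\Big(\frac1{|\mathcal Q|}\int_{\mathcal Q}|F|^2\Big)^{1/2},\qquad\|F\|_*=\lim_{K\to\infty}\|F\|_K,
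\]
where $\mathcal Q$ runs over all cubes of side at least $K$, in any orientation. For periodic $F$, the seminorm $\|F\|_*$ is the root mean square.

A \emph{Euclidean chain} consists of a velocity $U=\curl B$ and a pressure $p$ on $[0,T]\times\R^3$. We require $B$ and $p$ to be smooth, with all derivatives bounded, on each of finitely many time intervals. The cost is $\int\|\partial_tU+U\cdot\nabla U+\nabla p\|_*\,dt$ plus the sum of the $\|\cdot\|_*$ norms of the jumps. It is invariant under isometries and under $U\mapsto U(t/\ell,y/\ell)$. A chain with mean zero on any flat torus lifts to a Euclidean chain, whose cost is computed with normalized volume.

Let $W,W'$ be smooth profiles with values in a plane $P$, and let $\xi$ be a unit normal to $P$. Define $c(W,W')$ to be the infimum of the costs of Euclidean chains from $W(\xi\cdot y)$ to $W'(\xi\cdot y)$. By reflection, the sign of $\xi$ is immaterial. The function $c$ satisfies the triangle inequality and $c(W,W')\le\|W-W'\|_{L^2(S^1)}$, so it extends continuously to $L^2$ profiles.

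The first free move changes the wave vector of a unidirectional shear flow. It uses the pressureless solutions of DiPerna and Majda \cite{DM}.

\begin{lemma}\label{relayer}
Let $\psi$ be a smooth scalar profile, let $a\neq0$, let $\xi,\xi'\perp a$ be nonzero, and let $\theta,\theta'\in S^1$. For each $\eta>0$ there is a Euclidean chain from $\psi(\xi\cdot y+\theta)a$ to $\psi(\xi'\cdot y+\theta')a$ with zero force and three jumps, each of $\|\cdot\|_K$ norm less than $\eta$. The jump times, the number $K$ and the bounds on the chain can be chosen uniformly when $\psi$ is bounded in $C^\infty$ and $|a|,|\xi|,|\xi'|$ lie in a compact subset of $(0,\infty)$.
\end{lemma}

\begin{proof}
We pass through an intermediate unit wave vector in $a^\perp$ that is uniformly transverse to $\xi$ and $\xi'$. So it suffices to treat the case in which $|\xi\times\xi'|$ is bounded below, using two jumps. Put $s=(\xi'-\xi)\cdot y+\theta'-\theta$, and let $b\in a^\perp$ satisfy $b\cdot\xi=b\cdot\xi'=-1$. Choose a smooth profile $h$ with $h(s)\equiv s$ modulo $2\pi$ outside a set of small measure. Then
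\[
U=\delta\,h(s)\,b+\psi\big(\xi\cdot y+\theta+\delta t\,h(s)\big)\,a
\]
is an exact solution with zero pressure. At $t=0$ it is within $O(\delta)$ of the first flow. At $t=1/\delta$ it is within $O(\delta)$ of the second, outside a set of small density. It has mean zero and is periodic with respect to a lattice from a compact family, which gives a bounded potential and the uniformity.
\end{proof}

Euclidean chains can be run side by side in many small cubes of $M$. The proof of the resulting statement is in Appendix \ref{aux}.

\begin{lemma}\label{replace}
Let $u\in\df$, let $(\phi_j,a_j,\Psi_j)$, $j=0,1$, be waves, and put $W_j(x)=\Psi_j(x,\cdot)a_j(x)$. Let $d\geq0$ be continuous on $M$. Suppose that for each $x$ there is a smooth profile $W'(x)$, with values in a plane containing $a_0(x)$ and $a_1(x)$, such that
\[
\|W_0(x)-W'(x)\|_{L^2(S^1)}\le d(x),\qquad c\big(W'(x),W_1(x)\big)=0 ,
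\]
and suppose that these profiles are bounded in $C^1(S^1)$. Then for each $\eta>0$ and all small $\ell$ there is a chain from $u+w_0^\ell$ to $u+w_1^\ell$ of duration $O(\ell)$ and cost at most $\|d\|+\eta$.
\end{lemma}

Where a wave is undefined we set its profile equal to zero and choose its $a$ and $d\phi$ arbitrarily, of unit length. Taking $W'=W_1$ shows that the phase can be changed freely: the cost is then at most the $L^2(M\times S^1)$ distance between $W_0$ and $W_1$, plus $\eta$.

\section{Shear Flows}\label{shear}

In this section profiles take values in the horizontal plane $\R^2$, and $e_1,e_2,e_3$ is the standard basis. Our goal is the following.

\begin{proposition}\label{allshears}
If two profiles $W,W'$ have the same $L^2$ norm, then $c(W,W')=0$.
\end{proposition}

\subsection{Turning}

\begin{lemma}\label{turn}
If $\psi$ is a smooth scalar profile and $a,a'\in\R^2$ have the same length, then $c(\psi a,\psi a')=0$.
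\end{lemma}

\begin{proof}
We show that for small rational $\beta>0$
\begin{equation}\label{quadratic}
c\big(\psi e_1,\ \psi\,(\cos\beta\,e_1+\sin\beta\,e_2)\big)\le C\beta^2,
\end{equation}
where $C$ depends only on $\psi$. This suffices: by rotation invariance, a turn through any angle can be split into $O(1/\beta)$ such turns, at a total cost $O(\beta)$.

We work on $\T^3$. Choose smooth functions $F,G$ on $S^1$, with $\overline F=0$ and $|F'|\le1$, such that apart from a set of measure at most $\beta^2$ the circle consists of two arcs, on which
\begin{equation}\label{arcs}
F'=1,\ \ G=0\qquad\text{and}\qquad F'=-1,\ \ G=\beta^{-2},
\end{equation}
respectively. Let $\delta>0$ and $\lambda>0$ be small, with $1/\lambda\in\Z$. The weak shear $u=\delta F(x_1)e_2$ is a steady solution. For rational $s\in[0,\beta]$, consider the wave with $\Psi=\psi(\theta)$ and
\[
\phi_s=x_2-sx_1-\lambda G(x_1)\sin\frac{x_3}{\lambda},\qquad a_s=e_1+\Big(s+\lambda G'(x_1)\sin\frac{x_3}\lambda\Big)e_2 .
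\]
We have $d\phi_s(a_s)=0$, $\diver a_s=0$ and $|\nabla_{a_s}a_s|\le\lambda\|G''\|_\infty$.

Let this wave evolve on $u$, by Lemma \ref{drift}, for a time $\tau=\beta/(N\delta)$ with $N$ a large integer. By \eqref{residual}, the cost is at most $C_\beta\lambda\tau+O(\tau^2+\tau\ell)$. The profile $\psi$ does not change. Since $a_s$ is independent of $x_2$, equation \eqref{kelvinode} gives
\[
a(\tau)=a_s+\tau\delta F'\,(2n_2n-e_2)+O(\tau^2),\qquad n_2=n\cdot e_2 .
\]
The vector $2n_2n-e_2$ has length one. On the first arc in \eqref{arcs} we have $n=e_2+O(\beta)$. On the second we have $|n_2|\le\min(1,\beta^2/|\cos(x_3/\lambda)|)$, and this function has $L^2$ norm $O(\beta)$. So on both arcs $F'(2n_2n-e_2)$ is close to the \emph{same} vector:
\[
\|F'\,(2n_2n-e_2)-e_2\|\le C\beta .
\]
As $a_{s+\tau\delta}=a_s+\tau\delta e_2$, we obtain $\|a(\tau)-a_{s+\tau\delta}\|\le C\beta\tau\delta+O(\tau^2)$. By Lemma \ref{replace} with $W'=W_1$, we can now pass to the wave $(\phi_{s+\tau\delta},a_{s+\tau\delta},\psi)$ at cost $C\beta\tau\delta+O(\tau^2)+\eta$. The $O$ terms depend on $\beta,\delta,\lambda$, but not on $s$ or $N$.

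After $N$ such steps, $s$ has gone from $0$ to $\beta$. Two jumps of size $O(\delta)$ create and remove $u$. Two more uses of Lemma \ref{replace} connect $\psi(x_3/\ell)e_1$ to the first wave, and the last wave to $\psi(x_3/\ell)(\cos\beta\,e_1+\sin\beta\,e_2)$. These cost $C\beta^2+C_\beta\lambda+2\eta$. The total cost is at most
\[
C\beta^2+C_\beta\Big(\delta+\lambda+\frac\lambda\delta\Big)+C_{\beta,\delta,\lambda}(\tau+\ell)+(N+2)\eta .
\]
Choose $\delta$, $\lambda$, $\tau$, $\eta$ and $\ell$ small, in this order. Lifting the chain to $\R^3$ and rescaling it gives \eqref{quadratic}.
\end{proof}

\subsection{Collisions}
The idea of letting layers of a parallel flow collide elastically is due to Shnirelman \cite{Sh1,Sh2}. Lemma \ref{turn} provides such collisions with any scattering angle.

\begin{lemma}\label{collide}
Let $W$ be a profile that is constant on each of $N$ equal arcs, with values $v+a$ and $v-a$ on two adjacent ones. Let $W'$ be obtained by changing these two values to $v+a'$ and $v-a'$, where $|a'|=|a|>0$. Then $c(W,W')=0$.
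\end{lemma}

\begin{proof}
Let $I$ be the interior of the union of the two arcs, and fix $\eta>0$. Choose a smooth profile $W_*$ that equals $v$ on $I$ and is $\eta$-close in $L^2$ to $W$ off $I$. Choose a cutoff $\chi\in C_c^\infty(I)$ with $0\le\chi\le1$ that is $\eta$-close to $1$ on $I$, and a smooth profile $\psi$ that is $\eta$-close to $\operatorname{sign}\sin\theta$. Let $1/\ell$ be a large multiple of $N$. We connect, at cost $O(\eta)$ each,
\[
W(y_3)\ \longrightarrow\ W_*(y_3)+w^\ell\ \longrightarrow\ W_*(y_3)+w'^\ell\ \longrightarrow\ W'(y_3),
\]
where $w^\ell$ and $w'^\ell$ belong to the waves $(y_3,a,\chi\psi)$ and $(y_3,a',\chi\psi)$ on $\T^3$. The middle step is Lemma \ref{replace}, with $u=W_*$, intermediate profile $W_0$ and $d=0$. Its hypothesis is Lemma \ref{turn}.

For the first step, let $s\in S^1$ be a horizontal coordinate orthogonal to $a$, of period $2\pi$. Choose $q_0\in C_c^\infty(I)$ with mean zero such that $W$ is $O(\eta)$-close to $W_*+q_0a$. On the strip $S^1\times I$, each of $q_0(y_3)$ and $\chi(y_3)\psi(y_3/\ell)$ is $O(\eta)$-close to a function that equals $1$ on half the cells of a rectangular grid and $-1$ on the others. These two functions differ by a permutation of cells. A transposition of adjacent cells is approximated in measure by a smooth, compactly supported, area-preserving isotopy. So there is a smooth divergence-free field $b(t)$, $0\le t\le1$, compactly supported in the strip, that transports $q_0$ along a family $q(t)$ with $q(1)$ being $O(\eta)$-close to $\chi\psi(\cdot/\ell)$. Extend $b$ and $q$ to be constant along $a$, and put
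\[
U(t,y)=W_*(y_3)+\delta\,b(\delta t,y-tv)+q(\delta t,y-tv)\,a,\qquad0\le t\le1/\delta .
\]
This field is periodic with mean zero. Since $W_*=v$ on $I$, its force with zero pressure is $O(\delta^2)$. The cost, including a jump at each end, is $O(\eta)+O(\delta)$. The third step is of the same kind, with the isotopy reversed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{allshears}]
By continuity we may assume that $W$ and $W'$ are constant on $N$ equal arcs. Identify them with points of $\{z\in\C^N:\sum z_j=0\}$. The collisions of Lemma \ref{collide} generate a group of isometries of this space, and $c$ vanishes between any two points of an orbit closure. The group contains all permutations, and hence the collisions between any two entries.

Let $z$ maximize $\operatorname{Re}z_1$ over an orbit closure. Colliding the entries $1$ and $j$ shows that $z_1-z_j$ is real and nonnegative. Colliding entries $j,k\geq2$ produces another maximizer, so $z_j-z_k$ remains real after any rotation, and $z_j=z_k$. Thus $z=(r,-\frac r{N-1},\dots,-\frac r{N-1})$ with $r\geq0$, and $r$ is determined by the norm. So the orbit closures of $W$ and $W'$ meet.
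\end{proof}

\section{Three-Dimensional Fluids}\label{threeD}

We return to a general manifold $M$. The outcome of Section \ref{shear} is that only the energy density of a wave matters.

\begin{corollary}\label{local}
Let $u\in\df$ and $\eta>0$, and consider two waves with energy densities $e_0$ and $e_1$. For all small $\ell$ there is a chain from $u+w_0^\ell$ to $u+w_1^\ell$ of duration $O(\ell)$ and cost at most $\|\sqrt{e_0}-\sqrt{e_1}\|+\eta$.
\end{corollary}

\begin{proof}
Fix a small $\eta'>0$. In Lemma \ref{replace}, take $W'=(e_1/e_0)^{1/2}W_0$ where $\sqrt{e_0}\geq\eta'$, and $W'=W_1$ elsewhere. By Proposition \ref{allshears} the hypotheses hold with $d=|\sqrt{e_0}-\sqrt{e_1}|+2\eta'$.
\end{proof}

\subsection{Moving energy}
A \emph{geodesic pair} on an open set is a pair $(\phi,a)$ with $|a|=1$, $\nabla_aa=0$, $d\phi\ne0$ and $d\phi(a)=0$. Near any interior point there is such a pair with prescribed $a$ at that point: shoot geodesics orthogonally from a small disk, and let $\phi$ extend a coordinate on the disk. A \emph{patch} is an open coordinate ball in the interior of $M$ that carries three geodesic pairs $(\phi_k,a_k)$ with $a_1,a_2,a_3$ pointwise independent. Patches cover the interior.

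\begin{proposition}\label{transport}
Let $u\in\df$ and $\eta>0$. Consider two waves with the same total energy, each supported in some patch. For all small $\ell$ there is a chain from $u+w_0^\ell$ to $u+w_1^\ell$ whose duration and cost are both less than $\eta$.
\end{proposition}

\begin{proof}
Join the two patches by a finite sequence of overlapping ones, and place a wave of the same total energy in each overlap. This reduces us to two waves in one patch $\mathcal B$, with energy densities $e_0$ and $e_1$.

Choose a ball $\mathcal B'\Subset\mathcal B$ containing both supports, and $\chi\in C_c^\infty(\mathcal B)$ with $0\le\chi\le1$ and $\chi=1$ on $\mathcal B'$. Since $\int(e_1-e_0)=0$, there are $J_k\in C_c^\infty(\mathcal B')$ with $e_1-e_0=-\sum_{k=1}^3\diver(J_ka_k)$. Fix $\delta>0$. Starting from $E=e_0+\delta$, we reach $e_1+\delta$ in $3N$ stages of the form
\[
E\longmapsto E^+=E-\tfrac1N\diver(J_ka_k),
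\]
with $k$ running cyclically through $1,2,3$. For large $N$, all the intermediate functions satisfy $E\geq\delta/2$ and are bounded in $C^\infty$ independently of $N$. We shall realize the energy densities $\chi^2E$ one after another. By Corollary \ref{local}, passing to the first of them and from the last costs $O(\sqrt\delta)$.

Energy is carried by the third moment in \eqref{localenergy}. For $|r|<1$, the profile $\sqrt{2(1-r^2)}\sum_{j\geq1}r^{j-1}\cos j\theta$ has second moment $1$ and third moment $3r/\sqrt{2(1-r^2)}$. So there is a smooth family of profiles $\psi_\kappa$, $\kappa\in\R$, with $\overline{\psi_\kappa^2}=1$ and $\overline{\psi_\kappa^3}=\kappa$. Fix $\sigma>0$ and put $\tau=\sigma/N$. For the stage $E\mapsto E^+$, use the wave $(\phi_k,a_k,\Psi)$ with
\[
\Psi=\chi\sqrt E\,\psi_\kappa,\qquad\kappa=\frac{J_k}{\sigma E^{3/2}},\qquad\text{so that}\qquad\overline{\Psi^3}=\frac{J_k}\sigma .
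\]
Let it evolve for time $\tau$ by Lemma \ref{drift}, with the mean flow held equal to $u$. Below, $C$ may depend on $\delta$ but not on $\sigma$ or $N$, and $C_\sigma$ does not depend on $N$.

The force is at most $C+C_\sigma(\tau+\ell)$ by \eqref{residual}, because $\nabla_aa=0$ and $\overline{\Psi^2}$ does not involve $\sigma$. On $\mathcal B'$, equation \eqref{localenergy} gives $|e(\tau)-E^+|\le C\tau+C_\sigma\tau^2$, and $E^+\geq\delta/2$. Near the complement of $\mathcal B'$ we have $\kappa=0$ and $E^+=E$, so there $|\sqrt{e(\tau)}-\chi\sqrt{E^+}|\le C\tau$. Hence
\[
\|\sqrt{e(\tau)}-\chi\sqrt{E^+}\|\le C\tau+C_\sigma\tau^2 ,
\]
and Corollary \ref{local} takes us to the wave of the next stage at this cost, plus an arbitrarily small amount.

For small $\ell$, the whole chain has duration $3\sigma+O(\ell)$ and cost at most $O(\sqrt\delta)+C\sigma+C_\sigma/N$. Choose $\delta$, $\sigma$ and $1/N$ small, in this order.
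\end{proof}

\subsection{Realizing a relaxed solution}
An \emph{elementary force} is a field $G=\PP\diver(\rho^2a\otimes a)$, where $\rho$ is smooth and compactly supported in a patch, $\int\rho^2=1$, and $(\phi,a)$ is a geodesic pair near the support of $\rho$. We prove the following in Appendix \ref{aux}.

\begin{lemma}\label{hull}
Let $F\in H$. Suppose that $\ip{F,\varphi}=-\int R:\nabla\varphi$ for all $\varphi\in V$, where $R\geq0$ is continuous and $\int\tr R\le1$. Then $F$ lies in the closed convex hull in $H$ of the elementary forces.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{realization}]
Put $F=f-\E(u)$. By \eqref{reserve} and \eqref{relaxed}, the function $m$ is smooth and positive, and $\dot m=2\ip{F,u}$. By Lemma \ref{hull}, $F/m$ lies in the closed convex hull of the elementary forces at each time. Fix $\eta>0$. By continuity, $[0,T]$ splits into finitely many intervals, on each of which
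\begin{equation}\label{convex}
\Big\|F(t)-m(t)\sum_j\alpha_jG_j\Big\|\le\eta
\end{equation}
for a fixed finite convex combination of elementary forces $G_j=\PP\diver(\rho_j^2a_j\otimes a_j)$, with $\alpha_j>0$. Subdivide these intervals into steps of length $\tau$, which we may take comparable for all steps. The $O$ terms below may depend on $\eta$ but not on $\tau$.

Consider one step $[t_0,t_0+\tau]$. Suppose that the current state is $u(t_0)$ plus a wave of total energy $m(t_0)$ supported in a patch. Split the step into consecutive parts of lengths $\alpha_j\tau$. Define a continuous, piecewise smooth mean flow $\tilde u$ by $\tilde u(t_0)=u(t_0)$ and
\[
\partial_t(\tilde u-u)=F(t_0)-m(t_0)G_j\qquad\text{on the $j$th part}.
\]
Then $\tilde u=u+O(\tau)$ in $C^\infty$, and $\E(\tilde u)+m(t_0)G_j=f+O(\tau)$ on that part.

At the start of the $j$th part, let $\tilde m=m(t_0)+O(\tau)$ be the total energy of the current wave. Pause the clock and use Proposition \ref{transport} to replace this wave by $(\phi_j,a_j,\sqrt{2\tilde m}\,\rho_j\cos\theta)$. Then let the new wave evolve on $\tilde u$ by Lemma \ref{drift}. Since $\nabla_{a_j}a_j=0$, we have $\diver(\rho_j^2a_j)\,a_j=\diver(\rho_j^2a_j\otimes a_j)$, so \eqref{residual} gives
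\[
\|\E(\tilde u+w^\ell)-f\|=O(\tau+\ell).
\]
For small $\tau$ the wave stays in its patch. Integrating \eqref{localenergy} over $M$, we see that its total energy changes by $2\alpha_j\tau\,m(t_0)\ip{G_j,u(t_0)}+O(\tau^2)$ during this part.

Summing over $j$ and using \eqref{convex}, we find that at the end of the step
\[
\|\tilde u-u(t_0+\tau)\|+|\tilde m-m(t_0+\tau)|\le C\eta\tau+O(\tau^2),
\]
where $C$ depends only on the relaxed solution. A jump of comparable size restores the mean flow $u(t_0+\tau)$ and, by rescaling the wave, the energy $m(t_0+\tau)$. The next step can then begin.

We start the process with a jump from $u(0)$ that adds a wave of total energy $m_0$. It costs $\sqrt{m_0}+o(1)$ as $\ell\to0$. There are finitely many pauses, and we make their total duration and cost smaller than a number $\sigma$ that is much smaller than $\tau$ and than the length of the last part. They delay the chain by at most $\sigma$. As $f$ is smooth, this changes the cost relative to $f$ by $O(\sigma)$. We stop the chain at time $T$, which falls within the last part. For small $\ell$ its cost is at most
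\[
\sqrt{m_0}+C\eta T+O(\tau),
\]
and its endpoint is within $\sqrt{m(T)}+O(\tau)$ of $u(T)$. Choose $\eta$ and then $\tau$ small, and smooth the chain.
\end{proof}

\section{Future Directions}\label{future}

The most important question is whether the force can be dispensed with. Is the unforced equation globally well-posed for generic $u_0\in H$? By the proof of Theorem \ref{generic}, this would follow if, for each $T$, the data with smooth solutions on $[0,T]$ were dense in $H$. In our construction the force repeatedly removes small-scale debris, and we have no way to carry that debris along.

One can also ask for smallness in a stronger norm. In two dimensions a force that is small in $L^1_tC^1_x$ can change the distribution of vorticity only slightly. In three dimensions the unforced equations have first integrals that obstruct mixing in smooth topologies \cite{KKP}. We do not know for which $s>0$ Theorems \ref{density} and \ref{control} remain true in $L^1_tH^s_x$.

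Finally, Corollary \ref{stability} concerns perturbations that act over time. Whether the waves of \cite{HP} are stable under smooth perturbations of the initial velocity alone is not decided here.

\appendix

\section{Auxiliary Results}\label{aux}

\subsection{The proof of Proposition \ref{abundance}}

\begin{proof}
Extend $f$ smoothly to $[0,T+1]$, by zero if $f=0$. Let $P_N$ project onto the eigenfields of $A$ with eigenvalue at most $N$. For $0<\nu\le1$, solve the finite-dimensional system
\[
\partial_tv+P_N\PP\nabla_vv+\nu Av=P_Nf,\qquad v(0)=P_Nu_0 .
\]
The solution is smooth on $[0,T+1]$ and satisfies \eqref{energy}. By Korn's inequality, $\|v\|^2+\nu\int\|v\|_{H^1}^2dt\le C$, where constants may depend on $u_0,f,T$. If $f=0$, then $\Pi v=\Pi u_0$.

Put $z=A^{-1}(1-P_N)\PP\nabla_vv$ and $S=\Def(z-\nu v)$. Then $\ip{\E(v)-P_Nf,\varphi}=\int S:\nabla\varphi$ for all $\varphi\in V$. Since $\|z\|\le N^{-1/2}\|\Def z\|$ and $\|z\|_{L^6}\le C\|\Def z\|$, we have
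\[
\|\Def z\|^2=\ip{\nabla_vv,z}\le\|v\|_{L^6}\|\nabla v\|\,\|z\|_{L^3}\le CN^{-1/4}\|v\|_{H^1}^2\|\Def z\| .
\]
Hence $\int_0^{T+1}\|S\|\,dt\le C\sqrt\nu+C\nu^{-1}N^{-1/4}$. Given $\sigma\in(0,1)$, choose $\nu$ and then $N$ so that this is at most $\sigma^2$, and so that $\|(1-P_N)u_0\|^2+\int\|(1-P_N)f\|\,dt\le\sigma$.

Let a subscript $\sigma$ denote the time average over $[t,t+\sigma]$. Put
\[
u=v_\sigma,\qquad f'=(P_Nf)_\sigma,\qquad R=(v\otimes v)_\sigma-v_\sigma\otimes v_\sigma+S_\sigma+|S_\sigma|g\ \geq0 .
\]
The identity in \eqref{relaxed} holds with $f'$ in place of $f$, and $\int\|f'-f\|\,dt\le C\sigma$. We have $\|S_\sigma\|\le\sigma$ at every time. As $f$ is Lipschitz in time and $v$ is bounded, \eqref{energy} gives
\[
\|u\|^2+\int_M\tr R\le(\|v\|^2)_\sigma+C\sigma\le\|u_0\|^2+2\int_0^t\ip{f',u}\,ds+C\sigma .
\]
Testing the equation for $v$ with $u_0$ gives $\ip{v(t),u_0}\geq\|u_0\|^2-C\sigma$ for $t\le\sigma$, while $\|v(t)\|^2\le\|u_0\|^2+C\sigma$. Thus $\|u(0)-u_0\|\le C\sqrt\sigma$. It follows that $(u,f',C'\sqrt\sigma)$ is a relaxed solution for a suitable constant $C'$, and we take $\sigma$ small.
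\end{proof}

\subsection{The proof of Lemma \ref{replace}}

\begin{proof}
Let $\eta>0$. It is enough to obtain the cost $\|d\|+O(\eta)$.

\emph{Chains in the tangent spaces.} For $x\in M$ and $\theta_0,\theta_1\in S^1$, we build a Euclidean chain in $T_xM$ from $W_0(x)(d\phi_0(y)+\theta_0)$ to $W_1(x)(d\phi_1(y)+\theta_1)$. Let $\xi$ be a unit normal to the plane in the hypothesis, and identify that plane isometrically with $\R^2$. The pairs $(W'(x),W_1(x))$ form a precompact set in $L^2$. Choose among them an $\eta$-net with $J$ elements. For each element, choose a Euclidean chain joining its two profiles at cost less than $\eta/J$. Shear flows are steady, so we may give these $J$ chains a common duration. Now perform the following moves.
\begin{enumerate}
\item Change the wave vector to $\xi$ and the phase to $0$, by Lemma \ref{relayer}.
\item Jump to the first profile of the nearest element of the net. This jump has size at most $d(x)+\eta$.
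\item Follow the chosen chain, and then jump to $W_1(x)$. This jump has size at most $\eta$.
\item Change the wave vector to $d\phi_1$ and the phase to $\theta_1$, by Lemma \ref{relayer}.
\end{enumerate}
These chains have a common duration $T_*$, a common finite set of break times, and uniform bounds on their potentials and pressures.

Their costs are also small \emph{simultaneously}. Move (3) involves only $J$ chains up to isometry, and a supremum over them is at most their sum. So for large $K$ the following holds. The time integral of the supremum over $x,\theta_0,\theta_1$ of the $\|\cdot\|_K$ norm of the force is $O(\eta)$. The sum over the break times of the corresponding suprema of the jumps is $O(\eta)$, except for one jump, which takes place at a common time and has norm at most $d(x)+O(\eta)$.

\emph{Assembling them on $M$.} Let $\chi$ be a cutoff supported in the open unit cube centered at $0$, with $0\le\chi\le1$ and $\chi=1$ outside a subset of measure $\delta$. Let $L\geq K$. For small $\ell$ we can cover the supports of the two waves, up to a set of measure $\eta^2$, by disjoint cubes of side $L\ell$ in normal coordinates at their centers. To see this, use slightly shrunken grids in finitely many disjoint charts in which the metric is almost constant.

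For a cube centered at $x_0$, take the chain $(B,p)$ constructed above with
\[
\theta_0=\phi_0(x_0)/\ell,\qquad\theta_1=\phi_1(x_0)/\ell+T_*\,d\phi_1(u(x_0)).
\]
For $0\le t\le T_*\ell$, put $y=(x-x_0-tu(x_0))/\ell$ in normal coordinates. Add to $u$ the velocity $\ell\curl\big(\chi(y/L)B(t/\ell,y)\big)$, and use the pressure $\chi(y/L)\,p(t/\ell,y)$. Do this for all the cubes. Their supports stay disjoint, since neighboring cubes move relative to one another by $O(\ell^2)$.

On each cube, $u=u(x_0)+O(\ell)$ and the metric is Euclidean up to $O(\ell^2)$. Let $U=\curl B$, and let $h$ be the force of the Euclidean chain. The force on the cube is then
\[
\ell^{-1}\Big(\chi h+(\chi^2-\chi)\,U\cdot\nabla U+O_\delta(1/L)\Big)+O_{\delta,L}(1).
\]
Its integral over a time $T_*\ell$, in the $L^2(M)$ norm, is at most $O(\eta)+C_\eta\sqrt\delta+C_{\eta,\delta}/L+o(1)$ as $\ell\to0$. The projection $\PP$ can only decrease this. In the same way the jumps cost at most $\|d\|$ plus errors of this form. Here $\|d\|^2$ bounds the limit of the Riemann sums of $d(x_0)^2$.

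Finally, Taylor expansion of $\phi_0$ and $\phi_1$ shows that on each cube the Euclidean chain begins at $w_0^\ell+O(\ell)$ and ends at $w_1^\ell+O(\ell)$. Two more jumps, of size $O(\eta)+O(\sqrt\delta)+C_{\eta,\delta}/L+o(1)$, account for the cutoffs and the uncovered set. Choose $\delta$, $1/L$ and $\ell$ small, in this order.
\end{proof}

\subsection{The proof of Lemma \ref{hull}}

\begin{proof}
Every positive definite form on $\R^3$ is a positive combination of six linearly independent forms $a\otimes a$. For the identity, use the six axes of an icosahedron, and in general apply a linear map. Extend these vectors to geodesic pairs, and use a partition of unity consisting of squares. It follows that if $S$ is a smooth positive definite tensor field and $\chi$ is a cutoff supported in the interior, then $\chi^2S$ is a finite sum of nonnegative multiples of tensors $\rho^2a\otimes a$ of the elementary type.

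By the Hahn-Banach theorem it suffices to prove the following: if $\varphi\in H$ and $\ip{G,\varphi}\le\kappa$ for all elementary $G$, then $\ip{F,\varphi}\le\kappa$. The assumption says that the distribution $\kappa g+\Def\varphi$ is nonnegative on each $\rho^2a\otimes a$. By the above it is nonnegative on $\chi^2(S+\eps g)$, and hence on $S$, for every smooth $S\geq0$ with compact support in the interior. So it is a nonnegative tensor-valued measure. Its trace is the constant $3\kappa$, because $\diver\varphi=0$. Therefore $\kappa\geq0$ and $\Def\varphi\in L^\infty$. By Korn's inequality $\varphi\in V$, and so
\[
\ip{F,\varphi}=-\int_MR:\Def\varphi\le\kappa\int_M\tr R\le\kappa .\qedhere
\]
\end{proof}

\end{document}
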